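\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\newtheorem{prob}[theo]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\overline{\Delta}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ntf}{n_{\rm tf}}

\begin{document}

\title[Uniformization of order zero]
{On uniformization of order zero for rationally connected manifolds
and semi-positive holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14M22, Secondary 32H30, 32Q56, 53C55.}
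\keywords{Rational connectedness, Unirationality, Characteristic functions,
Holomorphic sectional curvature, Uniformization theorems, Runge approximation,
Very free rational curves, Truly flat tangent vectors.}

\begin{abstract}
We prove that every rationally connected projective manifold $X$ of dimension $n$
is the image of a holomorphic map $\C^n\to X$ whose characteristic function is
$O((\log r)^{n+\eps})$. For comparison, unirationality means domination with
growth $O(\log r)$. More generally, every holomorphic map from an
$m$-dimensional polydisc to $X$ is a limit of entire maps of growth
$O((\log r)^{m+\eps})$. This gives the converse of a theorem of
Campana-Winkelmann: a compact K\"ahler manifold is rationally connected if and
only if it is dominated by $\C^n$ with order less than two, and then order zero
can be achieved. The construction works on any complex manifold covered by very
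free rational curves, and in that generality the exponent $m$ is optimal. As an
application, we determine the least order of a surjection from $\C^n$ onto a
compact K\"ahler manifold with semi-positive holomorphic sectional curvature in
terms of its truly flat tangent vectors.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec-1}

A structure theorem for a curvature condition has two tasks: to split a manifold
into basic pieces, and to uniformize each piece. For compact K\"ahler manifolds
with semi-positive bisectional curvature, both were carried out by
Howard-Smyth-Wu \cite{HSW81} and Mok \cite{Mok88}. The universal cover is the
product of $\C^k$ and a compact Hermitian symmetric manifold, and the second
factor is a rational variety. In \cite{Mat18}, Matsumura asked for the
corresponding picture for semi-positive \emph{holomorphic sectional curvature}.
The first task is now complete. After the works \cite{HW20, Yan18, Mat22, ZZ23},
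it was shown in \cite{Mat25} that the universal cover is $\C^k\times F$, where
$F$ is a rationally connected projective manifold.

This paper is concerned with the second task, which goes back to the following
question.

\begin{prob}[{Yau, \cite[Problem 67]{Yau82}}]\label{prob-Yau}
Is a compact K\"ahler manifold with positive holomorphic sectional curvature
unirational?
\end{prob}

This is a case of the classical question whether rationally connected manifolds
are unirational. Nevanlinna theory places that question on a scale. The
\emph{characteristic function} and the \emph{order} of a meromorphic map $f$
from $\C^m$ to a hermitian manifold $(X,\omega)$ are
$$
T_f(r):=\int_1^r\frac{ds}{s^{2m-1}}\int_{\|x\|<s}f^*\omega\wedge(dd^c\|x\|^2)^{m-1},
\qquad
\rho_f:=\limsup_{r\to\infty}\frac{\log T_f(r)}{\log r}.
$$
We call $f$ \emph{non-degenerate} if its differential is surjective somewhere.
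When $X$ is projective, $f$ is rational exactly when $T_f(r)=O(\log r)$ (see
\cite{NW14}). Thus $X$ is unirational if and only if it receives a
non-degenerate map of growth $O(\log r)$. At the other end of the scale,
Campana-Winkelmann \cite{CW16}, extending a result of Noguchi-Winkelmann
\cite{NW12}, proved that a compact K\"ahler manifold of dimension $n$ which
receives a non-degenerate meromorphic map from $\C^n$ of order less than two is
rationally connected. Complex tori show that the bound two is sharp.

Maps \emph{into} an arbitrary rationally connected manifold have been constructed
only recently. Campana-Winkelmann \cite{CW23} found dense entire curves, and
Du-Guo-Xie \cite{DGX26} proved Runge approximation by algebraic curves.
An-Du-Guo-Wang-Xie \cite[Theorem 1.13]{ADGWX26} then proved that rationally
connected manifolds are Oka, and they deduced the same for compact K\"ahler
manifolds with semi-positive holomorphic sectional curvature. By \cite{For17b},
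these manifolds are therefore images of $\C^n$. To our knowledge, no bound was
known for the growth of such dominating maps, not even that the order can be
finite.

Our first result brings the growth down to a power of $\log r$.

\begin{theo}\label{thm-main}
For a compact K\"ahler manifold $X$ of dimension $n\ge1$, the following
conditions are equivalent.
\begin{itemize}
\item[(1)] $X$ is projective and rationally connected.
\item[(2)] For all $m\ge1$ and $\eps>0$, every holomorphic map from a
neighborhood of a closed polydisc in $\C^m$ to $X$ is a uniform limit on that
polydisc of holomorphic maps $f:\C^m\to X$ with
$$T_f(r)=O\big((\log r)^{m+\eps}\big).$$
\item[(3)] For every $\eps>0$, there is a surjective holomorphic map
$f:\C^n\to X$ with $T_f(r)=O((\log r)^{n+\eps})$.
\item[(4)] There is a non-degenerate meromorphic map $\C^n\dashrightarrow X$ of
order less than two.
\end{itemize}
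\end{theo}

The implication (4)$\Rightarrow$(1) is the theorem of Campana-Winkelmann. The
approximation in (2) without a growth bound follows from \cite{ADGWX26}. What is
new is that (1) implies the growth bounds in (2), (3), and (4). In particular
there is a gap: if a compact K\"ahler manifold is dominated with order less than
two, then it is dominated with order zero. We do not solve Problem
\ref{prob-Yau} itself. Theorem \ref{thm-main} proves the statement obtained from
it by replacing $\log r$ with $(\log r)^{n+\eps}$.

Our construction uses neither projectivity nor compactness, and it does not rely
on \cite{DGX26, ADGWX26}. A holomorphic map $c:\PP^1\to X$ is called \emph{very
free} if $c^*T_X$ is ample.

\begin{theo}\label{thm-general}
Let $(X,\omega)$ be a connected hermitian manifold of dimension $n\ge1$ such that
every point lies on a very free rational curve, and let $\eps>0$.
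\begin{itemize}
\item[(1)] Every holomorphic map from a neighborhood of a closed polydisc in
$\C^m$ to $X$ is a uniform limit on that polydisc of holomorphic maps
$f:\C^m\to X$ with relatively compact image and
$T_f(r)=O((\log r)^{m+\eps})$.
\item[(2)] If $X$ is compact, there is a holomorphic map $f:\C^n\to X$ with
$T_f(r)=O((\log r)^{n+\eps})$ such that every point of $X$ has a preimage at
which $f$ is locally biholomorphic.
\end{itemize}
The exponent in $(1)$ is optimal: for each $m\ge2$ there is such a manifold of
dimension $m$ for which every non-degenerate holomorphic map $f$ from $\C^m$
satisfies $T_f(r)\ge c(\log r)^m$ for some $c>0$ and all large $r$.
\end{theo}

We now return to curvature. Let $(X,g)$ be a K\"ahler manifold. A tangent vector
$v$ is \emph{truly flat} if $R_g(v,\bar x,y,\bar z)=0$ for all $x,y,z$.
Following \cite{Mat18}, we write $\ntf(X,g)$ for the maximum over $p\in X$ of the
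codimension of the space of truly flat vectors in $T_{X,p}$.

\begin{theo}\label{thm-hsc}
Let $(X,g)$ be a compact K\"ahler manifold of dimension $n\ge1$ with
semi-positive holomorphic sectional curvature, and put $k:=n-\ntf(X,g)$.
\begin{itemize}
\item[(1)] The base of the maximal rationally connected fibration of $X$ has
dimension $k$.
\item[(2)] If $k=0$, for instance if the holomorphic sectional curvature is
quasi-positive, then for every $\eps>0$ there is a surjective holomorphic map
$f:\C^n\to X$ with $T_f(r)=O((\log r)^{n+\eps})$.
\item[(3)] If $k>0$, then there is a surjective holomorphic map $\C^n\to X$ of
order two, and no non-degenerate meromorphic map from $\C^n$ has smaller order.
\end{itemize}
\end{theo}

Statement (1) is the equality asked for in \cite[Problem 4.1 (4)]{Mat18}; one
inequality was proved in \cite{Mat18, Mat25}. Outside the K\"ahler category,
slow domination does not restrict the fundamental group at all.

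\begin{cor}\label{cor-twistor}
For every $\eps>0$, every finitely presented group is the fundamental group of a
compact complex threefold which is the image of a holomorphic map $f$ from
$\C^3$ with $T_f(r)=O((\log r)^{3+\eps})$.
\end{cor}

The main difficulty is that a family of rational curves over a disc need not
extend to a larger disc, because the parameter space of the curves may be
hyperbolic. We get around this by changing the direction in which the map is
rational. Suppose that a map is defined for $x_1\in\PP^1$ and $|x_2|<R$, and is
constant along $x_1=\infty$. After a shear $x_1\mapsto x_1+Ax_2^d$, it is almost
constant near $|x_2|=R$, as long as $x_1$ stays in a disc whose radius is a large
power of $R$. It can then be closed up to a map defined for $x_2\in\PP^1$. We
repeat this cyclically in all the variables. Each step multiplies both the degree
of the rational curves and the logarithm of the radii by fixed factors, and this
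produces polylogarithmic growth.

Several ingredients have earlier sources. Iterated shears go back to the
constructions of Fatou-Bieberbach maps in \cite{DE86, RR88}. Our gluing lemma is
a one-variable form of Forstneri\v c's gluing of sprays
\cite[Chapter 5]{For17a}. The use of grafted rational curves for Runge
approximation is due to Gournay \cite{Gou12}; see also \cite{DGX26}, which treats
one-dimensional sources and projective targets. The lower bound rests on the
Chern-Levine-Nirenberg integration by parts, in the spirit of Sibony-Wong
\cite{SW81}.

Section \ref{Sec-2} collects the tools for gluing. Section \ref{Sec-3} contains
the proofs of the results above, and Section \ref{Sec-4} lists some questions
that remain open.

\section{Preliminaries}\label{Sec-2}

We write $|\cdot|$ for the maximum norm and $\|\cdot\|$ for the Euclidean norm.
We put $\Delta^m(r):=\{x\in\C^m : |x|<r\}$, omitting $m$ or $r$ when it equals
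one, and $dd^c:=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$. A closed
polydisc is a product of closed discs, possibly a point. \lq\lq Near $Q$" means
on an open neighborhood of $Q$. Throughout, $(X,\omega)$ is a hermitian manifold
of dimension $n$, and distances in $X$ are measured by $\omega$.

\subsection{Majorants of holomorphic maps}\label{subsec-2-1}

Let $f:W\to X$ be a holomorphic map. We call $\varphi:W\to\mathbb R$ a
\emph{majorant} of $f$ if it is locally the maximum of finitely many smooth
functions $\psi$ with $dd^c\psi\ge f^*\omega$. Majorants pull back to majorants
under holomorphic maps. Regularizing the maximum shows that
$dd^c\varphi\ge f^*\omega$ as currents. Hence, for $W=\C^m$, Jensen's formula
gives
\begin{equation}\label{eq-jensen}
T_f(r)\le\tfrac12\max_{\|x\|=r}\varphi(x)+O(1).
\end{equation}

\subsection{Very free rational curves and tubular coordinates}\label{subsec-2-2}

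Let $\cH$ be the set of very free maps $c:\PP^1\to X$. The graph of $c$ has
normal bundle $c^*T_X$, whose $H^1$ vanishes. By Kodaira's theorem \cite{Kod62},
$\cH$ is a complex manifold with tangent spaces $H^0(\PP^1,c^*T_X)$, and
holomorphic families of very free maps correspond to holomorphic maps to $\cH$.
Since also $H^1(\PP^1,c^*T_X(-2))=0$, the maps
\begin{equation}\label{eq-ev}
\cH\to T_X,\ \ c\mapsto(c(0),c'(0)),
\qquad
\cH\to X\times X,\ \ c\mapsto(c(0),c(\infty))
\end{equation}
are submersions. Every point of a rationally connected projective manifold lies
on a very free rational curve (see \cite[IV.3.9]{Kol96}).

The following facts are standard (cf. \cite[Section 3.3]{For17a}).

\begin{lemm}\label{lem-tube}
Let $Q\subset\C^N$ be a closed polydisc, and let $g$ be a holomorphic map near
$Q$ to a complex manifold $Y$.
\begin{itemize}
\item[(1)] There is a holomorphic map $\hat g$ near
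$Q\times\{0\}\subset\C^N\times\C^{\dim Y}$ such that $\hat g(q,0)=g(q)$ and
$(q,v)\mapsto(q,\hat g(q,v))$ is biholomorphic onto a neighborhood of the graph
of $g|_Q$. We call $\hat g$ \emph{tubular coordinates} along $g$.
\item[(2)] Let $\pi:Z\to Y$ be a holomorphic submersion, and suppose that $g$
lifts to a holomorphic map $\tilde g$ near $Q$ to $Z$. Then there is a
holomorphic map $\sigma$ from a neighborhood of the graph of $g|_Q$ to $Z$ with
$\pi(\sigma(q,y))=y$.
\end{itemize}
\end{lemm}

\begin{proof}
Over a slightly larger open polydisc, $g^*T_Y$ is trivial by Grauert's theorem,
and the graph has a Stein neighborhood by \cite{Siu76}. By Cartan's Theorem B, a
frame of $g^*T_Y$ extends to holomorphic vector fields on this neighborhood which
are tangent to the fibers $\{q\}\times Y$. Composing their flows gives (1).

In tubular coordinates along $\tilde g$ and $g$, the map $\pi$ becomes a map
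$\pi(q,v)$ with $\pi(q,0)=0$ and $\partial_v\pi(q,0)$ surjective. By Theorem B,
this differential has a holomorphic right inverse $J(q)$. Inverting
$y\mapsto\pi(q,J(q)y)$ near $y=0$ gives (2).
\end{proof}

We use two kinds of families of rational curves.

\begin{defi}\label{def-fam}
\ \\
$\bullet$ A \emph{sphere field} on an open set $O\subset\C^N\times X$ is a
holomorphic map $\Sigma:O\times\PP^1\to X$ with $\Sigma(q,y,0)=y$.
\\
$\bullet$ Identify an open subset of $X$ with a neighborhood of $0\in\C^n$ by
holomorphic coordinates. A \emph{based family} over a complex manifold $P$ is a
holomorphic map $G:\Delta^n(b)\times P\times\PP^1\to X$, for some $b>0$, such
that $G(u,p,\infty)=u$.
\end{defi}

The parameter $u$ of a based family provides the room needed to correct gluing
errors.

\subsection{Gluing and grafting}\label{subsec-2-3}

\begin{lemm}\label{lem-glue}
Let $\PP^1=D^+\cup D^-$ be an open cover with $D^+$ bounded in $\C$. There is a
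constant $M\ge1$, unchanged under dilations of the cover, with the following
property. Let $P$ be a complex manifold, let $0<\delta<b$, and let
$$E:\Delta^n(b)\times P\times(D^+\cap D^-)\to\C^n$$
be a holomorphic map with $|E|\le\eta\le\delta/(4M)$. Then there are holomorphic
maps $a^\pm:\Delta^n(b-\delta)\times P\times D^\pm\to\C^n$ such that
$|a^\pm|\le M\eta$, $a^-(u,p,\infty)=0$, and
$$
a^-=a^++E(u+a^+,p,\zeta)\qquad\text{for }\zeta\in D^+\cap D^-.
$$
\end{lemm}

\begin{proof}
Take a smooth function $0\le\chi\le1$ with compact support in $D^+$ which equals
one near $\PP^1\setminus D^-$. For a bounded holomorphic function $e$ on
$D^+\cap D^-$, put
$$
Ke(\zeta):=\frac1\pi\int_\C\frac{e(\xi)\,\partial\chi/\partial\bar\xi}{\zeta-\xi}\,dA(\xi),
\qquad e^+:=(\chi-1)e-Ke,\qquad e^-:=\chi e-Ke.
$$
Then $e^\pm$ is holomorphic on $D^\pm$, $e^-(\infty)=0$, and $e^--e^+=e$. We have
$\sup|e^\pm|\le M\sup|e|$ with a dilation invariant constant $M$, and
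holomorphic dependence on parameters is preserved.

Consider $a\mapsto E(u+a,p,\zeta)^+$ on the set of holomorphic maps
$a:\Delta^n(b-\delta)\times P\times D^+\to\C^n$ with $|a|\le M\eta$. It maps this
set to itself. By Cauchy's estimate, its Lipschitz constant is at most
$M\eta/(3\delta/4)\le1/3$. Let $a^+$ be its fixed point, and put
$a^-:=E(u+a^+,p,\zeta)^-$.
\end{proof}

The next lemma inserts rational curves into a family of discs. The function $t$
may have any number of poles in $D_0$.

\begin{lemm}\label{lem-graft}
Let $Q$ be a closed polydisc, let $h$ be a holomorphic map near $Q\times\cD(R)$
to $X$, and let $D_0\Subset D\Subset\Delta(R)$ be open sets. Let $\Sigma$ be a
sphere field on an open set $O$ which contains $(q,h(q,\zeta))$ for all
$(q,\zeta)\in Q\times\overline D$. For every $\eta>0$ there is $\eta'>0$ with the
following property.

Let $t$ be a holomorphic map near $Q\times\overline D$ to $\PP^1$ with
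$|t|<\eta'$ on $Q\times(\overline D\setminus D_0)$. Then there is a holomorphic
map $h'$ near $Q\times\cD(R)$ to $X$ which is $\eta$-close to $h$ on
$Q\times(\cD(R)\setminus D)$ and $\eta$-close to
$\Sigma(q,h(q,\zeta),t(q,\zeta))$ on $Q\times D$.
\end{lemm}

\begin{proof}
Take tubular coordinates $\hat h(q,\zeta,v)$ along $h$. Choose $b>0$ so that they
are defined for $|v|\le2b$ and $(q,\hat h(q,\zeta,v))\in O$ for
$\zeta\in\overline D$ and $|v|\le2b$. Put
$$H(q,\zeta,v):=\Sigma\big(q,\hat h(q,\zeta,v),t(q,\zeta)\big).$$
If $\eta'$ is small, then for $q$ near $Q$, $\zeta\in D\setminus\overline{D_0}$,
and $|v|<b$ we can write $H(q,\zeta,v)=\hat h(q,\zeta,v+E(v,q,\zeta))$. Here
$|E|\le C\eta'$, where $C$ does not depend on $t$.

Apply Lemma \ref{lem-glue} with $D^+=D$, $D^-=\PP^1\setminus\overline{D_0}$, and
$\delta=b/2$, and set $u=0$. The maps $H(q,\zeta,a^+)$ for $\zeta\in D$ and
$\hat h(q,\zeta,a^-)$ for $\zeta\notin\overline{D_0}$ agree on the overlap, so
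they define $h'$. We have $|a^\pm|\le MC\eta'$. Since $\PP^1$ is compact,
$\Sigma$ is uniformly continuous on the product of $\PP^1$ with any compact
subset of $O$. This gives the required estimates, uniformly in $t$.
\end{proof}

\section{Proof of the results}\label{Sec-3}

We first approximate a given map by a based family (Proposition
\ref{prop-runge}). We then extend a based family to an entire map of slow growth
(Proposition \ref{prop-ext}). All growth estimates are in the second part, which
is independent of the first.

\subsection{Approximation by based families}\label{subsec-3-1}

We write $z=(z',\zeta)\in\C^{m-1}\times\C$. The small extra parameter $w$ below
is needed for the induction.

\begin{prop}\label{prop-runge}
Suppose that every point of $X$ lies on a very free rational curve. Then
$({\rm A}_m)$ holds for all $m\ge1$, and $({\rm B}_m)$ holds for all $m\ge0$.
\begin{itemize}
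\item[$({\rm A}_m)$] Let $N\ge0$, and let $f(w,z)$ be a holomorphic map near
$\{0\}\times\cD^m\subset\C^N\times\C^m$ to $X$. There is $\delta>0$ such that $f$
is a uniform limit on $\cD^N(\delta)\times\cD^m$ of maps $G(0,w,z',\zeta)$, where
$G$ is a based family over a neighborhood of $\cD^N(\delta)\times\cD^{m-1}$.
\item[$({\rm B}_m)$] For every holomorphic map $g$ near $\cD^m$ to $X$, there is
a holomorphic map $z\mapsto c_z$ near $\cD^m$ to $\cH$ with $c_z(0)=g(z)$.
\end{itemize}
\end{prop}

\begin{proof}
Statement $({\rm B}_0)$ is the hypothesis. In Steps \ref{step1}--\ref{step3} we
deduce $({\rm A}_m)$ from $({\rm B}_{m-1})$. In Step \ref{step4} we deduce
$({\rm B}_m)$ from $({\rm A}_m)$.

Given $f$, choose $\rho>1$ such that $f$ is holomorphic near
$\{0\}\times\cD^{m-1}\times\cD(\rho)$. Put $S:=\{|\zeta|=\rho\}$, $p:=(w,z')$,
and $o:=f(0,0)$. For $\theta\in[0,1]$, put
$$\gamma(\theta,p,\zeta):=f(\theta p,\theta\zeta).$$
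We will deform the boundary values of $f$ on $S$ to the constant $o$ along this
homotopy, keeping $f$ almost unchanged for $|\zeta|\le1$.

\begin{step}[Local models]\label{step1}
Fix $(\theta_0,\zeta_0)\in[0,1]\times S$, and put
$g(z'):=\gamma(\theta_0,(0,z'),\zeta_0)$. Using tubular coordinates along $g$, we
write the points near its graph as $(z',y)$ with $y\in\C^n$. By
$({\rm B}_{m-1})$, the map $g$ lifts to $\cH$. Let $v(z')\in\C^n$ be the
derivative at $0$ of the lifted curve, in these coordinates. Let $e_1,\dots,e_n$
be the standard basis, and put $e_0:=0$.

Apply Lemma \ref{lem-tube} (2) to the first submersion in \eqref{eq-ev}. For a
small $\beta>0$, we obtain sphere fields $\Sigma_0,\dots,\Sigma_n$ on a
neighborhood $O$ of the graph of $g|_{\cD^{m-1}}$ such that
$$
\Sigma_i(z',y,s)=y+s\big(v(z')+\beta e_i\big)+O(s^2)\qquad(s\to0).
$$
For small $\sigma\in\C^n$, start from $y$ and apply $\Sigma_0,\Sigma_1,\dots,
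\Sigma_n$ in succession with the values
\begin{equation}\label{eq-times}
s_0=-(\sigma_1+\dots+\sigma_n),\quad s_1=\sigma_1,\quad\dots,\quad s_n=\sigma_n.
\end{equation}
The resulting point is $y+\beta\sigma+O(|\sigma|^2)$. The inverse function
theorem gives a smaller neighborhood $O'\subset O$ of the graph and a holomorphic
map $\sigma(z',y,y')$, defined for $(z',y),(z',y')\in O'$, with the following
properties. The succession above leads from $y$ to $y'$, all intermediate points
lie in $O$, and $\sigma(z',y,y)=0$. We call these data a \emph{local model}.

Since $[0,1]\times S$ is compact, there is $\delta>0$ with the following
property. Put $P:=\cD^N(\delta)\times\cD^{m-1}$. Then $f$ is holomorphic near
$P\times\cD(\rho)$, and for every interval $J\subset[0,1]$ and every arc
$I\subset S$ of lengths at most $\delta$, there is a local model with
\begin{equation}\label{eq-lebesgue}
(z',\gamma(\theta,p,\zeta))\in O'\qquad\text{for all }(\theta,p,\zeta)\in J\times P\times I.
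\end{equation}
\end{step}

\begin{step}[Deformation of the boundary values]\label{step2}
By a \emph{loop} we mean a continuous map $\ell:P\times S\to X$ which is
holomorphic in $p$ on the interior of $P$. We call $\ell$ \emph{attainable} if,
for every $\eta>0$, there is a holomorphic map $h$ near $P\times\cD(\rho)$ to $X$
which is $\eta$-close to $f$ on $P\times\cD$ and $\eta$-close to $\ell$ on
$P\times S$. Clearly $f|_{P\times S}$ is attainable.

\begin{claim}\label{claim-move}
Let $\ell$ be an attainable loop, and let $I\subsetneq S$ be a closed arc. Let
$\Sigma$ be a sphere field on an open set $O$ which contains
$(z',\ell(p,\zeta))$ for all $(p,\zeta)\in P\times I$. Let $s:P\times S\to\C$ be
continuous, holomorphic in $p$ on the interior of $P$, and zero for
$\zeta\notin I$. Then the loop $\ell'$ which equals $\Sigma(z',\ell,s)$ over $I$
and $\ell$ elsewhere is attainable.
\end{claim}

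\begin{proof}[Proof of Claim \ref{claim-move}]
Take $h$ as in the definition of attainability of $\ell$, with $\eta$ small. It
is holomorphic near $P\times\cD(R)$ for some $R>\rho$. Choose thin annular
sectors
$$I\subset D_0\Subset D\Subset\Delta(R)\setminus\cD$$
such that $(z',h)\in O$ on $P\times\overline D$. Choose points $\zeta_1,\zeta_2$
in the two components of $D_0\setminus S$.

The function $s$ is a uniform limit of finite sums
$\sum_\alpha p^\alpha s_\alpha(\zeta)$, where each $s_\alpha$ is continuous and
vanishes outside $I$. Extend $s_\alpha$ by zero to the compact set
$S\cup(\PP^1\setminus D_0)$, whose complement has two components. By Mergelyan's
theorem, it is a uniform limit there of rational functions $t_\alpha$ with poles
only at $\zeta_1,\zeta_2$. Put
$$
t(p,\zeta):=\sum_\alpha p^\alpha t_\alpha(\zeta)
+\kappa\big((\zeta-\zeta_1)^{-K}+(\zeta-\zeta_2)^{-K}\big),
$$
where $K$ exceeds all the pole orders of the $t_\alpha$, and $\kappa\ne0$ is then
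chosen small. The last term ensures that $t$ has no indeterminacy, so $t$ is a
holomorphic map to $\PP^1$. We can make $t$ arbitrarily small on
$P\times(\overline D\setminus D_0)$ and arbitrarily close to $s$ on $P\times S$.

Let $h'$ be given by Lemma \ref{lem-graft}. It is close to $h$ outside $D$, in
particular on $P\times\cD$. Over $S\cap D$ it is close to $\Sigma(z',h,s)$. The
latter equals $h$ outside $I$. Over $I$ it tends to $\ell'$ as $\eta\to0$, by the
uniform continuity of $\Sigma$. This proves the claim.
\end{proof}

For a continuous function $\theta:S\to[0,1]$, put
$\ell_\theta(p,\zeta):=\gamma(\theta(\zeta),p,\zeta)$. Suppose that $\ell_\theta$
is attainable, that $\theta'=\theta$ outside an arc $I$, and that
$\theta(I)\cup\theta'(I)\subset J$, where $I$ and $J$ are as in
\eqref{eq-lebesgue}. Then $\sigma(z',\ell_\theta,\ell_{\theta'})$ is defined over
$I$ and vanishes at its endpoints. We extend it by zero and apply Claim
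\ref{claim-move} successively to $\Sigma_0,\dots,\Sigma_n$ with the functions
\eqref{eq-times}. This shows that $\ell_{\theta'}$ is attainable.

By subtracting small multiples of the members of a fine partition of unity on
$S$, we can pass from $\theta\equiv1$ to $\theta\equiv0$ in finitely many such
changes. Hence the constant loop $o$ is attainable.
\end{step}

\begin{step}[Closing up at infinity]\label{step3}
Take $c\in\cH$ with $c(0)=o$, and take coordinates centered at $c(\infty)$. A
local section of the second submersion in \eqref{eq-ev} gives $b>0$, a
neighborhood $V$ of $o$, and a sphere field $\Sigma$ on $\Delta^n(2b)\times V$
with $\Sigma(u,y,\infty)=u$.

By Step \ref{step2}, there is a holomorphic map $h$ near $P\times\cD(R)$, for
some $R>\rho$, which is as close as we like to $f$ on $P\times\cD$ and satisfies
$h(P\times S)\subset V$. Choose concentric annuli
$$
S\subset A=\{r_1<|\zeta|<r_2\}\Subset D_0\Subset D\Subset\Delta(R)\setminus\cD
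$$
with $h(P\times\overline D)\subset V$. By Runge's theorem, there is a rational
function $t(\zeta)$ which is arbitrarily small outside $D_0$ and arbitrarily
large on $\overline A$.

Apply Lemma \ref{lem-graft} with $Q=\cD^n(b)\times P$, regarding $h$ as
independent of $u$. We obtain a map $h'(u,p,\zeta)$ which is close to
$h(p,\zeta)$ on $Q\times\cD$ and has the form $u+E(u,p,\zeta)$ near
$Q\times\overline A$. Here $E$ can be made arbitrarily small while $A$ stays
fixed. We can therefore apply Lemma \ref{lem-glue} with $D^+=\Delta(r_2)$ and
$D^-=\PP^1\setminus\cD(r_1)$, and define
$$
G(u,p,\zeta):=\begin{cases}
h'(u+a^+,p,\zeta)&\text{for }\zeta\in D^+,\\
u+a^-&\text{for }\zeta\in D^-.
\end{cases}
$$
This is a based family over a neighborhood of $P$, and $G(0,p,\zeta)$ is close to
$f$ on $P\times\cD$. Thus $({\rm A}_m)$ holds.
\end{step}

\begin{step}[Completion of the induction]\label{step4}
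Let $g$ be as in $({\rm B}_m)$, and let $\hat g(z,w)$ be tubular coordinates
along it. Apply $({\rm A}_m)$ to $\hat g$, with $N=n$. After decreasing $\delta$,
we obtain a based family $G$ such that
$$
G(0,w,z)=\hat g\big(z,w+e(w,z)\big),\qquad|e|<\delta/4,
$$
for $|w|\le\delta$ and $z$ near $\cD^m$. By Cauchy's estimate,
$w\mapsto-e(w,z)$ is a contraction of $\cD^n(\delta/4)$. Its fixed point $w(z)$
is holomorphic in $z$, and $\mathrm{id}+\partial_we$ is invertible at $w(z)$. Put
$$c_z(s):=G(0,w(z),z',\zeta+s)\qquad(s\in\PP^1).$$
Then $c_z(0)=g(z)$. The derivatives $\partial G/\partial w_j$ give sections of
$c_z^*T_X$ which vanish at $s=\infty$ and span the fiber at $s=0$. Hence every
direct summand of $c_z^*T_X$ has positive degree, that is, $c_z\in\cH$. Thus
$({\rm B}_m)$ holds.
\end{step}
This completes the proof of Proposition \ref{prop-runge}.
\end{proof}

\subsection{Extension with polylogarithmic growth}\label{subsec-3-2}

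In this subsection, $X$ is an arbitrary hermitian manifold.

\begin{prop}\label{prop-ext}
Let $G_0$ be a based family over a neighborhood of $\cD^{m-1}$, and let
$\eps>0$. Then $x\mapsto G_0(0,x)$ is a uniform limit on $\cD^m$ of holomorphic
maps $f:\C^m\to X$ with relatively compact image and
$T_f(r)=O((\log r)^{m+\eps})$.
\end{prop}

\begin{proof}
For $m=1$, the map $G_0(0,\cdot)$ is defined on $\PP^1$ and has growth
$O(\log r)$. Assume that $m\ge2$. We label the coordinates of $\C^m$ cyclically,
so that $x_{k+m}=x_k$. In particular, the $\PP^1$-variable of $G_0$ is
$x_0=x_m$. The other sequences below are not periodic.

\setcounter{step}{0}
\begin{step}[Choice of constants]\label{stepA}
After rescaling the coordinates on $X$, we may assume that they are defined near
$\cD^n(3)$, and that $G_0$ is holomorphic near
$\cD^n(2)\times\cD^{m-1}(\lambda^3)\times\PP^1$ for some $\lambda\in(1,2)$.
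Choose $C_0$ with $\omega\le C_0\,dd^c\|u\|^2$ on $\Delta^n(3)$. Choose $R_0\ge1$
such that $G_0$ takes values in the chart and $|G_0-u|<1$ whenever
$|x_0|>R_0/\lambda$. Let $M$ be the constant of Lemma \ref{lem-glue} for the
cover of $\PP^1$ by $\Delta(\lambda)$ and $\PP^1\setminus\cD$.

Fix an integer $q\ge2$ such that
\begin{equation}\label{eq-q}
\log12<\eps\log q\qquad\text{and}\qquad q\log\lambda>2.
\end{equation}
For a large number $L$, put
$$
R_1=\dots=R_{m-1}:=\lambda^3,\qquad R_k:=\exp(Lq^k)\quad(k\ge m).
$$
For $k\ge0$, put
$$
A_k:=R_{k+m}^2,\qquad\delta_k:=\frac{8M}{R_{k+m}},\qquad
b_k:=2-\sum_{j<k}\delta_j,\qquad\tau:=\sum_{j\ge0}\delta_j.
$$
Then $\tau\to0$ as $L\to\infty$. We take $L$ so large that $\tau<\lambda-1$ and
$R_m\ge\max(R_0,\lambda^4,2)$. In particular, $b_k>1$ for all $k$.

Finally, we choose degrees $d_k$ and radii $\rho_k$. For $0\le k\le m-2$, put
$\rho_k:=\lambda$ and take an integer $d_k$ with $d_k\log\lambda>12$ and
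$A_k\lambda^{-d_k}\le1/R_{k+m}$. For $k\ge m-1$, put
$$\rho_k:=R_{k+1}^{1/2}/\lambda,\qquad d_k:=6q^{m-1}.$$
In the second range we have $R_{k+m}=R_{k+1}^{q^{m-1}}$. Hence, for all $k\ge0$,
\begin{equation}\label{eq-shear}
d_k\log\lambda>12,\qquad
A_k\Big(\frac{\lambda\rho_k}{R_{k+1}}\Big)^{d_k}\le\frac1{R_{k+m}},\qquad
\rho_k\le\frac{R_{k+1}}\lambda.
\end{equation}
The sequence $\rho_k$ is non-decreasing and tends to infinity.
\end{step}

\begin{step}[Exchange of the rational direction]\label{stepB}
We construct based families $G_k$ with the following properties.
\begin{itemize}
\item[(i)$_k$] $G_k$ is defined for $|u|<b_k$, $x_k\in\PP^1$, and $|x_j|<R_j$ for
$k<j<k+m$.
\item[(ii)$_k$] If $|x_k|>R_k/\lambda$, then $G_k$ takes values in the chart and
$|G_k-u|<1$.
\end{itemize}
These hold for $k=0$. Assume that $G_k$ is given. Since $G_k-u$ vanishes at
$x_k=\infty$, the Schwarz lemma gives
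\begin{equation}\label{eq-schwarz}
|G_k-u|\le R_k/|x_k|\qquad\text{for }|x_k|\ge R_k.
\end{equation}
Put $y:=\lambda x_{k+1}/R_{k+1}$. Let $\sigma_k:\C^m\to\C^m$ be the shear which
replaces $x_k$ by
$$x_k':=x_k+A_ky^{d_k}$$
and keeps the other coordinates. We restrict it to the polydisc
$\{|x_j|<R_j:k<j\le k+m\}$. Here $|x_k|<R_{k+m}\le A_k/2$, so on the annulus
$1<|y|<\lambda$ we have
\begin{equation}\label{eq-size}
\tfrac12A_k|y|^{d_k}\le|x_k'|\le\tfrac32A_k|y|^{d_k}.
\end{equation}
In particular $|x_k'|\ge A_k/2\ge R_k$. By \eqref{eq-schwarz}, on this annulus
$$
G_k(u,\sigma_k(x))=u+E(u,x),\qquad
|E|\le\frac{2R_k}{A_k}\le\frac2{R_{k+m}}=\frac{\delta_k}{4M}.
$$
Apply Lemma \ref{lem-glue} in the variable $y$, with the remaining coordinates
$x_j$ as parameters. We obtain maps $a^\pm$ for $|u|<b_{k+1}$ with
$|a^\pm|\le\delta_k/4$. Define
$$
\Phi_k(u,x):=\big(u+a^+(u,x),\sigma_k(x)\big),\qquad
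G_{k+1}:=\begin{cases}
G_k\circ\Phi_k&\text{for }|y|<\lambda,\\
u+a^-&\text{for }|y|>1.
\end{cases}
$$
Then $G_{k+1}$ is a based family which satisfies (i)$_{k+1}$ and (ii)$_{k+1}$.
Moreover, \eqref{eq-shear} gives
\begin{equation}\label{eq-near}
|\Phi_k-\mathrm{id}|\le\delta_k\qquad\text{on }\Delta^n\times\Delta^m(\rho_k).
\end{equation}
\end{step}

\begin{step}[Construction of majorants]\label{stepC}

\begin{claim}\label{claim-major}
There are majorants $\varphi_k$ of $G_k$ on $\{x_k\ne\infty\}$ and constants
$\mu_k>0$, $c_k\in\mathbb R$ with the following properties.
\begin{itemize}
\item[(a)] $\big|\varphi_k-\mu_k\log|x_k|-c_k\big|\le\mu_k$ for $|x_k|\ge R_k$.
\item[(b)] $\varphi_{k+1}=\varphi_k\circ\Phi_k$ for
$|x_{k+1}|\le R_{k+1}/\lambda$.
\item[(c)] $\mu_{k+1}=2d_k\mu_k$ and $c_{k+1}\le c_k+\mu_k\log A_k$.
\end{itemize}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-major}]
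By compactness, the function
$$
\varphi_0:=C_1\Big(\|u\|^2+\sum_{j=1}^{m-1}|x_j|^2\Big)+\frac{\mu_0}2\log(1+|x_0|^2)
$$
is a majorant of $G_0$ when $C_1$ and $\mu_0$ are large. Increasing $\mu_0$, we
obtain (a) with $c_0=0$, and we may assume that $\mu_0\ge9nC_0$.

Assume that $\varphi_k$ is given. On $|y|<\lambda$, the function
$\varphi_k\circ\Phi_k$ is a majorant of $G_{k+1}$. On $1<|y|<\lambda$, property
(a) and \eqref{eq-size} give
$$
\big|\varphi_k\circ\Phi_k-c_k-\mu_k\log A_k-d_k\mu_k\log|y|\big|\le2\mu_k.
$$
On $|y|>1$, the map $G_{k+1}$ takes values in $\Delta^n(3)$. Therefore
$$
\psi:=c_k+\mu_k\log A_k+d_k\mu_k\big(2\log|y|-\tfrac12\log\lambda\big)+C_0\|G_{k+1}\|^2
$$
is a majorant of $G_{k+1}$ there, and its last term lies between $0$ and
$9nC_0\le\mu_k$. On the annulus we obtain
$$
\big|\psi-\varphi_k\circ\Phi_k-d_k\mu_k\big(\log|y|-\tfrac12\log\lambda\big)\big|\le3\mu_k.
$$
Since $d_k\log\lambda>12$, we have $\psi<\varphi_k\circ\Phi_k$ for
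$1<|y|<\lambda^{1/4}$, and $\psi>\varphi_k\circ\Phi_k$ for
$\lambda^{3/4}<|y|<\lambda$. Hence
$$
\varphi_{k+1}:=\begin{cases}
\varphi_k\circ\Phi_k&\text{for }|y|\le1,\\
\max(\varphi_k\circ\Phi_k,\psi)&\text{for }1<|y|<\lambda,\\
\psi&\text{for }|y|\ge\lambda
\end{cases}
$$
is a majorant of $G_{k+1}$ which satisfies (b). It satisfies (a) with
$\mu_{k+1}:=2d_k\mu_k$ and
$$
c_{k+1}:=c_k+\mu_k\log A_k+d_k\mu_k\big(2\log(\lambda/R_{k+1})-\tfrac12\log\lambda\big).
$$
Since $R_{k+1}\ge\lambda$, property (c) follows.
\end{proof}
\end{step}

\begin{step}[Passage to the limit]\label{stepD}
Put $\Omega_k:=\Delta^m(\rho_k-\tau)$. By \eqref{eq-near}, for $l>k$ the
composition
$$\Phi_k\circ\Phi_{k+1}\circ\dots\circ\Phi_{l-1}(0,x)$$
is defined for $x\in\Omega_k$ and lies within $\tau$ of $(0,x)$. By Montel's
theorem and a diagonal argument, we can let $l\to\infty$ along a subsequence for
which these maps converge for every $k$. The limits
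$\Psi_k:\Omega_k\to\Delta^n\times\Delta^m(\rho_k)$ satisfy
$$
|\Psi_k(x)-(0,x)|\le\tau,\qquad\Psi_k=\Phi_k\circ\Psi_{k+1}\quad\text{on }\Omega_k.
$$
By the definition of $G_{k+1}$ and by (b), the formulas
$$
f:=G_k\circ\Psi_k,\qquad\varphi:=\varphi_k\circ\Psi_k\qquad\text{on }\Omega_k
$$
are compatible for different $k$. They define a holomorphic map $f:\C^m\to X$ and
a majorant $\varphi$ of $f$.

On $\cD^m\subset\Omega_0$ we have $f=G_0\circ\Psi_0$, which tends uniformly to
$G_0(0,\cdot)$ as $L\to\infty$. By induction on $k$, the image of $G_k$, and
hence that of $f$, lies in the compact set
$G_0(\cD^n(2)\times\cD^{m-1}(\lambda^3)\times\PP^1)\cup\cD^n(3)$.

It remains to estimate the growth. Fix $L$, and let $C$ and $c$ denote positive
constants independent of $k$ and $x$. Since $d_k=6q^{m-1}$ for $k\ge m-1$ and
$\log A_k=2Lq^{k+m}$, property (c) gives
$$\mu_k\le C(12q^{m-1})^k,\qquad c_k\le C(12q^m)^k.$$
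For $k\ge m$, property (a) and the maximum principle in the variable $x_k$ yield
$$
\varphi\le c_k+\mu_k(1+\log R_{k+1})\le C(12q^m)^k\qquad\text{on }\Omega_k.
$$
Given $x$ with $|x|$ large, take the least $k$ with $x\in\Omega_k$. Then
$|x|\ge\rho_{k-1}-\tau$, so $\log|x|\ge cq^k$. By \eqref{eq-q}, we obtain
$$\varphi(x)\le C(q^k)^{m+\eps}\le C(\log|x|)^{m+\eps}.$$
Now \eqref{eq-jensen} gives $T_f(r)=O((\log r)^{m+\eps})$.
\end{step}
This completes the proof of Proposition \ref{prop-ext}.
\end{proof}

\begin{rem}\label{rem-short}
For the mere existence of a non-degenerate map of slow growth, one very free curve
$c$ is enough, and Proposition \ref{prop-runge} is not needed. We may assume that
$c'(0)\ne0$. Take $\Sigma(u,y,s)$ as in Step \ref{step3} of Subsection
\ref{subsec-3-1}, and let $y$ run over a small $(n-1)$-dimensional polydisc
transversal to $c$ at $c(0)$. This gives a based family $G_0$ such that
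$G_0(0,\cdot)$ is locally biholomorphic at the origin. Proposition \ref{prop-ext}
then applies.
\end{rem}

\subsection{Proof of Theorem \ref{thm-general}}\label{subsec-3-3}

\begin{proof}[Proof of $(1)$ and $(2)$]
An affine change of variables does not affect the growth condition, so we may
assume that the polydisc is $\cD^m$. Then (1) follows from $({\rm A}_m)$ with
$N=0$ and Proposition \ref{prop-ext}.

By Forn\ae ss-Stout \cite{FS77}, every connected complex manifold of dimension
$n$ is the image of a locally biholomorphic map $g$ from $\Delta^n$. When $X$ is
compact, we have $g(\Delta^n(r))=X$ for some $r<1$. Fix $r<r'<1$. If a
holomorphic map $f$ is sufficiently close to $g$ on $\cD^n(r')$, the inverse
function theorem shows that every point of $g(\cD^n(r))$ is the image under $f$
of a point where $df$ is invertible. Thus (2) follows from (1).
\end{proof}

For the last assertion of Theorem \ref{thm-general}, let $m\ge2$ and consider
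$$
U:=\big\{[Z]\in\PP^m:|Z_2|^2+\dots+|Z_m|^2<|Z_0|^2+|Z_1|^2\big\}
$$
with the Fubini-Study form $dd^c\log\|Z\|^2$. This domain contains a line and is
homogeneous under $U(2,m-1)$. Hence every point of $U$ lies on a very free
rational curve in $U$, and it suffices to prove the following.

\begin{prop}\label{prop-sharp}
Every non-degenerate holomorphic map $f:\C^m\to U$ satisfies
$T_f(r)\ge c(\log r)^m$ for some $c>0$ and all large $r$.
\end{prop}

\begin{proof}
Write $f=[f_0:\dots:f_m]$ with entire functions having no common zero. After a
unitary change of $(Z_0,Z_1)$, we may assume that the divisor $H:=\{f_0=0\}$
contains a point $x^*$ at which $df$ is invertible. The function $f_1$ has no
zero on $H$. Thus $\psi:=\sum_{j\ge2}|f_j/f_1|^2$ is smooth and plurisubharmonic
near $H$, and $0\le\psi<1$ on $H$. Put $v:=\log(1+\|x\|^2)$ and
$$
I_j(t):=\int_{H\cap\{v<t\}}(dd^c\psi)^j\wedge(dd^cv)^{m-1-j}\qquad(0\le j\le m-1).
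$$
The functions $f_j/f_1$ with $j\ge2$ are coordinates on $H$ near $x^*$. Hence
$I_{m-1}(t)$ is bounded below by a positive constant for large $t$.

Take a smooth convex function $\vartheta$ with $-1\le\vartheta'\le0$,
$\vartheta\ge t/2$ on $[0,t]$, and $\vartheta=0$ on $[2t,\infty)$. Then
$dd^c\vartheta(v)\ge-dd^cv$. For $0\le j\le m-2$, put
$\Theta:=(dd^c\psi)^j\wedge(dd^cv)^{m-2-j}$. Stokes's theorem on $H$ gives
$$
\frac t2I_{j+1}(t)\le\int_H\vartheta(v)\,dd^c\psi\wedge\Theta
=\int_H(\psi-1)\,dd^c\vartheta(v)\wedge\Theta\le I_j(2t).
$$
By iteration, $I_0(t)\ge ct^{m-1}$ for large $t$. On the other hand, Stokes's
theorem also gives
$$
I_0(\log(1+r^2))\le n_H(r):=r^{2-2m}\int_{H\cap\{\|x\|<r\}}(dd^c\|x\|^2)^{m-1}.
$$
Hence $n_H(r)\ge c(\log r)^{m-1}$ for large $r$. The first main theorem (see
\cite{NW14}) states that $\int_1^rn_H(s)\,ds/s\le T_f(r)+O(1)$, and the assertion
follows.
\end{proof}

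\subsection{Proof of Theorem \ref{thm-main}, Theorem \ref{thm-hsc}, and
Corollary \ref{cor-twistor}}\label{subsec-3-4}

\begin{proof}[Proof of Theorem \ref{thm-main}]
A rationally connected projective manifold satisfies the hypothesis of Theorem
\ref{thm-general}, so (1) implies (2). The argument with \cite{FS77} in
Subsection \ref{subsec-3-3} shows that (2) implies (3). A surjective holomorphic
map is non-degenerate, so (3) implies (4). Under (4), the manifold $X$ is
rationally connected by \cite{CW16}. It then has no non-zero holomorphic
$2$-form, and so it is projective by Kodaira's criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-hsc}]
We use \cite[Theorem 1.1 and Remark 1.2]{Mat25}. These state that the maximal
rationally connected fibration of $X$ is a locally constant fibration $X\to Y$
with a rationally connected projective fiber $F$, and that the universal cover of
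$(X,g)$ is holomorphically isometric to the product of the Euclidean space
$\C^{\dim Y}$ and $(F,g_F)$ for some K\"ahler metric $g_F$. Put $d:=\dim F$.

The truly flat vectors of the product are the sums of a tangent vector of
$\C^{\dim Y}$ and a truly flat vector of $F$. So (1) follows if $F$ has a point
with no non-zero truly flat vector. Suppose that it has none; in particular
$d\ge1$. A truly flat vector $v$ satisfies $\iota_v\Theta=0$, where $\Theta$ is
the curvature form of $g_F$. The Todd form of bidegree $(d,d)$ is a homogeneous
polynomial of degree $d$ in the entries of $\Theta$, so it is also annihilated by
$\iota_v$. Being of top degree, it vanishes at every point of $F$. The
Hirzebruch-Riemann-Roch theorem then gives $\chi(F,\mathcal O_F)=0$. This
contradicts $\chi(F,\mathcal O_F)=1$, which holds because $F$ is rationally
connected. Hence $\dim Y=k$.

If $k=0$, then $X=F$, and (2) follows from Theorem \ref{thm-main}. Assume that
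$k>0$. Let $\nu:\C^k\times F\to X$ be the universal covering map. Let
$h:\C^d\to F$ be a surjection of order zero, given by Theorem \ref{thm-main} when
$d\ge1$. The map $f(a,x):=\nu(a,h(x))$ from $\C^k\times\C^d$ to $X$ is
surjective. The pull-back of the K\"ahler form by $f$ is the sum of the Euclidean
form of $\C^k$ and $h^*\omega_F$. By Fubini's theorem,
$$T_f(r)=c(r^2-1)+O(T_h(r))$$
for some $c>0$, where the last term is absent when $d=0$. Thus $f$ has order two.
Since $X$ is not rationally connected, \cite{CW16} excludes any smaller order.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-twistor}]
Every finitely presented group is the fundamental group of a closed oriented
four-manifold. By Taubes's theorem \cite{Tau92}, its connected sum with
sufficiently many copies of $\overline{\C\PP}{}^2$ has an anti-self-dual metric.
The twistor space of this metric is a compact complex threefold. It is a smooth
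fiber bundle over the four-manifold, and the fibers are rational curves with
normal bundle $\mathcal O(1)^{\oplus2}$ (see \cite{AHS78}). Hence it has the
given fundamental group, and Theorem \ref{thm-general} (2) applies.
\end{proof}

\section{Open problems related to uniformization}\label{Sec-4}

For a rationally connected projective manifold $X$ of positive dimension, let
$e(X)$ be the infimum of the numbers $e$ for which there is a non-degenerate
meromorphic map $f:\C^{\dim X}\dashrightarrow X$ with $T_f(r)=O((\log r)^e)$.
Theorem \ref{thm-main} shows that
$$1\le e(X)\le\dim X,$$
and $e(X)=1$ when $X$ is unirational. Our maps can be kept in a small
neighborhood of a single rational curve, and Proposition \ref{prop-sharp} shows
that such local constructions cannot lower the upper bound in general. An
improvement must therefore use the global geometry of $X$.

\begin{prob}\label{prob-exp}
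Let $X$ be a rationally connected projective manifold.
\begin{itemize}
\item[(1)] Is $e(X)$ bounded independently of $\dim X$?
\item[(2)] Does $e(X)=1$ hold when $X$ has a K\"ahler metric with positive
holomorphic sectional curvature?
\item[(3)] Is $e(X)>1$ for a very general hypersurface of degree $n+1$ in
$\PP^{n+1}$ when $n$ is large?
\end{itemize}
\end{prob}

Question (2) is a weak form of Problem \ref{prob-Yau}. An affirmative answer to
(3) would show that these Fano hypersurfaces are not unirational.

Finally, Theorem \ref{thm-hsc} (1) shows that the rationally connected factor in
the structure theorem has no truly flat direction at some point. In view of Mok's
theorem, one may ask for more.

\begin{prob}\label{prob-pos}
If a rationally connected projective manifold has a K\"ahler metric with
semi-positive holomorphic sectional curvature, does it have one with positive
holomorphic sectional curvature?
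\end{prob}

\end{document}
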